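\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tors}{Tors}

\title[On involutions of six-manifolds]{On involutions of simply connected six-manifolds and applications to conjugation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
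We prove that every closed simply connected smooth $6$-manifold has a smooth orientation reversing involution. This settles, in the negative, the smooth six dimensional case of the question of Raymond and Schultz on simply connected manifolds without finite symmetry. The proof builds every such manifold from three complex projective varieties by connected sums and surgeries on $2$-spheres, and carries complex conjugation through these operations.

As an application, we determine which simply connected $6$-manifolds carry a conjugation in the sense of Hausmann, Holm, and Puppe, and exactly which $3$-manifolds occur as the fixed set. No assumption is made on spin structures or on torsion in homology.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A closed manifold is called \emph{asymmetric} if no nontrivial finite group acts on it effectively. Aspherical examples go back to Conner, Raymond, and Weinberger \cite{CRW}. Raymond and Schultz asked whether an asymmetric manifold can be simply connected and, as a weaker question, whether a closed simply connected manifold can fail to have an involution; see \cite{BH} and the survey \cite{PuppeSurvey}.

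The work on this question has concentrated on dimension six. Here simply connected manifolds are classified, and their cohomology rings are given by nearly arbitrary cubic forms. Puppe \cite{Puppe} used this freedom to produce simply connected spin $6$-manifolds on which no nontrivial finite group acts effectively and preserving orientation. Kreck \cite{Kreck} proposed an obstruction to orientation reversing involutions as well. His conclusion for smooth manifolds was withdrawn in the corrigendum, and the examples that remain are not smoothable.

In the other direction, Olbermann \cite{Olb1,Olb2} used modified surgery to construct involutions on a large class of spin $6$-manifolds with torsion free cohomology, among them examples of Puppe. As far as we know, this left as possible asymmetric manifolds those that are not spin, those with torsion in their homology, and the spin manifolds outside of Olbermann's class. We show that none of them is asymmetric.

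\subsection{Results}
We write $b(X)$ for the total dimension of $H^*(X;\FF_2)$. If $F$ is the fixed set of an involution of a closed manifold $M$, then $b(F)\le b(M)$ by Smith theory, and the involution is called \emph{maximal} when equality holds.

\begin{Thm}[\ref{main}]
Every closed simply connected smooth $6$-manifold $M$ has a smooth orientation reversing involution. It can be chosen to be maximal, to act by $-1$ on $H_2(M;\ZZ)$, and to have a connected $3$-dimensional fixed set.
\end{Thm}

So in dimension six both questions of Raymond and Schultz have a negative answer for smooth manifolds. The theorem cannot be improved to give a larger group, because on Puppe's manifolds a finite group acting effectively has order at most two. Our arguments are specific to dimension six, and we make no claim about the question in other dimensions.

The involution comes from the following description of $6$-manifolds, whose proof rests on the classification of Wall \cite{Wall} and Jupp \cite{Jupp}.

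\begin{Thm}[\ref{structure}]
Every closed simply connected smooth $6$-manifold is obtained by surgeries on $2$-spheres from a connected sum of copies of $\CP^3$, $\CP^2\times\CP^1$, and $(\CP^1)^3$.
\end{Thm}

Each of these three varieties has its complex conjugation. The point is that the $2$-spheres can be taken to be doubles of discs with boundary in the fixed set. The surgery is then equivariant, and its effect on the fixed set is a Dehn surgery.

Hausmann, Holm, and Puppe \cite{HHP} isolated a class of involutions, the \emph{conjugations}, whose equivariant cohomology looks like that of complex conjugation on $\CP^n$. We recall the definition in \ref{cohomology}. A conjugation can only exist on a space with no mod $2$ cohomology in odd degrees. For simply connected $6$-manifolds we solve the realization problem completely.

\begin{Thm}[\ref{realization}]
Let $M$ be a closed simply connected smooth $6$-manifold with $H^3(M;\FF_2)=0$, and let $F$ be a closed connected $3$-manifold. The following are equivalent:
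\begin{enumerate}
\item $M$ has a smooth conjugation with fixed set diffeomorphic to $F$.
\item There is an isomorphism $H^2(M;\FF_2)\to H^1(F;\FF_2)$ that preserves triple cup products and takes $w_2(M)$ to $w_1(F)$.
\end{enumerate}
\end{Thm}

For the spin manifolds in his class, and orientable $F$, this is due to Olbermann \cite{Olb2}.

\begin{Cor}[\ref{allmanifolds}]
A closed simply connected smooth $6$-manifold has a conjugation if and only if $H^3(M;\FF_2)=0$. Every closed connected $3$-manifold is the fixed set of a conjugation on such a manifold.
\end{Cor}

The second statement was proved for orientable $3$-manifolds in \cite{Olb1}.

\subsection{Outline}
In section \ref{surgery} we define a class of involutions that we call real, and show that it is closed under connected sums and under surgery on $2$-spheres. In section \ref{models} we prove the structure theorem and deduce the existence of involutions. Section \ref{conjugations} is about conjugations. We alter the fixed set at the cost of adding copies of $S^3\times S^3$ in \ref{changing}, and we remove those copies in \ref{cancelling}.

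\subsection{Notation and conventions}
Manifolds and involutions are smooth. From now on, a \emph{$6$-manifold} is closed, oriented, and simply connected, unless we say otherwise. Homology and cohomology have integer coefficients when none are shown, and $b_i$ is the $i^{th}$ rational Betti number.

We denote by $\RR^{p,q}$ the space $\RR^p\oplus\RR^q$ with the involution that negates the second summand, and by $D(\RR^{p,q})$ and $S(\RR^{p,q})$ its unit disc and sphere. A manifold with an involution is always given an invariant Riemannian metric.

\section{Real involutions and surgery}\label{surgery}
In this section we describe the operations that will be used to build $6$-manifolds, first without an involution and then with one.

\subsection{Surgery on $2$-spheres}
Let $M$ be a $6$-manifold, and let $s\in H_2(M)=\pi_2(M)$ satisfy $\langle w_2(M),s\rangle=0$. By Whitney's theorems $s$ is represented by an embedded sphere, which is unique up to isotopy since $6\ge 2\cdot 2+2$. The normal bundle has rank four and vanishing $w_2$, so it is trivial. Because $\pi_2(O(4))=0$, the trivialization is unique up to homotopy and a constant element of $O(4)$.

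\begin{Def}
We write $M[s]$ for the result of surgery on this sphere, in which $S^2\times D^4$ is replaced by $D^3\times S^3$. Its diffeomorphism type depends only on $M$ and $s$.
\end{Def}

For example, $M[0]=M\#(S^3\times S^3)$.

\begin{lemma}\label{effect}
The manifold $M[s]$ is simply connected, $H_2(M[s])=H_2(M)/\ZZ s$, and $\chi(M[s])=\chi(M)-2$. Moreover $b(M[s])=b(M)+2$ if $s\in 2H_2(M)$, and $b(M[s])=b(M)-2$ otherwise.
\end{lemma}
\begin{proof}
The complement $M^\circ$ of the open tube is simply connected and has the same $H_2$ as $M$, since the sphere has codimension four. We get $M[s]$ from $M^\circ$ by attaching a $3$-cell along $s$ and then a $6$-cell. This gives the first sentence. The second follows because, by Poincar\'e duality, $b(M)=4+4\dim H_2(M;\FF_2)-\chi(M)$ for any $6$-manifold.
\end{proof}

\subsection{Real involutions}
Let $\tau$ be an involution of $M$ with fixed set $F$. If $c$ is a $2$-chain with boundary in $F$, then $c-\tau c$ is a cycle. This defines the \emph{doubling map}
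$$\delta:H_2(M,F)\to H_2(M).$$

\begin{Def}
An involution of a $6$-manifold is \emph{real} if its fixed set is a connected $3$-manifold and its doubling map is surjective.
\end{Def}

A real involution reverses orientation, as its fixed set has odd codimension. It acts by $-1$ on $H_2(M)$, as it does so on the image of $\delta$.

\begin{lemma}\label{discs}
Let $\tau$ be real, let $\gamma_1,\dots,\gamma_k$ be disjoint embedded circles in $F$, and let $c_i\in H_2(M,F)$ have boundary $[\gamma_i]$. Then there are disjoint embedded discs $D_i$ that represent $c_i$ and meet $F$ exactly in $\partial D_i=\gamma_i$, such that the $S_i=D_i\cup\tau D_i$ are disjoint smoothly embedded spheres. In particular $[S_i]=\delta c_i$, and $S_i$ is equivariantly diffeomorphic to $S(\RR^{2,1})$.
\end{lemma}
\begin{proof}
The normal bundle of $F$ has rank three, so over $\gamma_i$ it has a nowhere zero section. Exponentiating it gives a thin annulus with $\gamma_i$ as one boundary circle, and the union of this annulus with its image under $\tau$ is smooth. The other boundary circle bounds a singular disc in $M$. Two classes in $H_2(M,F)$ with the same boundary differ by an element of $H_2(M)=\pi_2(M)$, so we can choose the disc so that, together with the annulus, it represents $c_i$.

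Now we use general position, keeping the annuli fixed. Since $2+3<6$ the interiors of the discs can be made to miss $F$. Since $2+2<6$ their projections to the manifold $(M-F)/\tau$ can be made to be disjoint embeddings.
\end{proof}

Because $F$ is connected, every class in $H_1(F)$ is represented by an embedded circle. So the lemma applies to any single $c\in H_2(M,F)$.

\begin{prop}\label{standard}
Any connected sum of copies of $\CP^3$, $\CP^2\times\CP^1$, and $(\CP^1)^3$ has a maximal real involution.
\end{prop}
\begin{proof}
Complex conjugation on the three varieties has fixed sets $\RP^3$, $\RP^2\times\RP^1$, and $(\RP^1)^3$, so it is maximal. In each case $H_2$ is generated by projective lines defined over $\RR$, and such a line is the double of a hemisphere. So these involutions are real.

The tangent space at a fixed point of a real involution is $\RR^{3,3}$, which has equivariant isometries of both orientations. We can therefore form oriented connected sums equivariantly, and the fixed set is the connected sum of the fixed sets. The discs of Lemma \ref{discs} can be chosen to miss the balls that are removed, so the new involution is real. It is maximal since $b(X\#Y)=b(X)+b(Y)-2$ for closed connected manifolds.
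\end{proof}

\subsection{Equivariant surgery}

\begin{lemma}\label{equivariantsurgery}
Let $\tau$ be real, and let $S=D\cup\tau D$ be a sphere as in Lemma \ref{discs}, with equator $\gamma$ and homology class $s$. Suppose $\langle w_2(M),s\rangle=0$. Then $\gamma$ has trivial normal bundle in $F$. For each framing of $\gamma$, the manifold $M[s]$ has a real involution that agrees with $\tau$ outside a tube around $S$, and whose fixed set is the result of surgery on $\gamma$ with that framing.
\end{lemma}
\begin{proof}
Let $\nu$ be the normal bundle of $S$, and choose an orthonormal trivialization $t$ of $\nu$ over $D$. Over $\gamma$, the $+1$ eigenbundle of $\tau$ on $\nu$ is the normal bundle of $\gamma$ in $F$. Through $t$ it determines a loop $P$ in the Grassmannian $\Gr_2(\RR^4)$ of unoriented planes. For a plane $Q$, let $R_Q$ be the orthogonal involution with fixed space $Q$, and put $R=R_{\RR^2\oplus 0}$. Then $R\circ t\circ\tau$ trivializes $\nu$ over $\tau D$, and the clutching function of $\nu$ is the loop $R\,R_{P}$ in $SO(4)$.

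The group $\pi_1\Gr_2(\RR^4)$ has order two, and is generated by the loop
$$\operatorname{span}(\cos\theta\,e_1+\sin\theta\,e_3,\ e_2),\qquad 0\le\theta\le\pi.$$
The corresponding clutching function is one full rotation of the $(e_1,e_3)$-plane, which generates $\pi_1SO(4)$. As $w_2(\nu)=0$, the loop $P$ must be null homotopic. By lifting a null homotopy along $O(4)\to\Gr_2(\RR^4)$, we can change $t$ so that $P$ is constant at $\RR^2\oplus 0$. The two trivializations then agree over $\gamma$, and after an equivariant smoothing they give an equivariant isomorphism $\nu\cong S\times\RR^{2,2}$. In particular we get a framing of $\gamma$ in $F$.

The loop that rotates both factors of $\RR^2\oplus\RR^2$ once is null homotopic in $SO(4)$. So it extends over $D$, and composing $t$ with the extension changes the framing of $\gamma$ by one twist. Hence all framings occur.

We now replace the tube $S(\RR^{2,1})\times D(\RR^{2,2})$ by $D(\RR^{2,1})\times S(\RR^{2,2})$. This gives an involution on $M[s]$. On fixed sets it replaces $S^1\times D^2$ by $D^2\times S^1$, so the new fixed set is as claimed, and it is connected.

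Finally, by general position every class in $H_2(M)=H_2(M^\circ)$ is the double of a disc lying in the complement $M^\circ$ of the tube. Since $H_2(M^\circ)\to H_2(M[s])$ is surjective, the new involution is real.
\end{proof}

\begin{prop}\label{maximal}
If $M$ has a maximal real involution and $\langle w_2(M),s\rangle=0$, then $M[s]$ has a maximal real involution.
\end{prop}
\begin{proof}
Choose $c$ with $\delta c=s$, and apply Lemmas \ref{discs} and \ref{equivariantsurgery}. Let $F'$ be the new fixed set, and let $E$ be the exterior of $\gamma$ in $F$. In this proof the homology of $E$, $F$, and $F'$ has $\FF_2$ coefficients. Both $H_1(F)$ and $H_1(F')$ are quotients of $H_1(E)$ by a single element, so $b(F')\ge b(F)-2$.

If $s\notin 2H_2(M)$, then $b(M[s])=b(M)-2\le b(F')$ by \ref{effect}, and the involution is maximal.

If $s=2s'$, we take $c=2c'$ with $\delta c'=s'$, so that $\gamma$ is zero in $H_1(F)$. Then the meridian is nonzero in $H_1(E)$, and $\dim H_1(E)=\dim H_1(F)+1$. By Poincar\'e duality the kernel of $H_1(\partial E)\to H_1(E)$ is one dimensional. It does not contain the meridian, so it is spanned by some longitude. For the framing given by this longitude we have $H_1(F')=H_1(E)$, and therefore $b(F')=b(F)+2=b(M[s])$.
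\end{proof}

\section{Building $6$-manifolds from three varieties}\label{models}
In this section no involution appears until the last theorem. We first reduce to the case $H_3=0$, where the classification is simple, and then realize all values of the invariants.

\subsection{Removing the third homology}

\begin{lemma}\label{removing}
Every $6$-manifold is obtained by surgeries on $2$-spheres from a $6$-manifold with $H_3=0$.
\end{lemma}
\begin{proof}
Let $y\in H_3(M)$. The Hurewicz map $\pi_3(M)\to H_3(M)$ is onto, so by the Whitney trick $y$ is represented by an embedded $3$-sphere. Its normal bundle is trivial because $\pi_2(SO(3))=0$. Let $M^\circ$ be the complement of an open tube around it, and let $M'=M^\circ\cup(D^4\times S^2)$ be the result of surgery. Then $M'$ is simply connected, $\chi(M')=\chi(M)+2$, and $H_2(M')=H_2(M^\circ)$. Surgery on $0\times S^2\subset M'$ gives back $M$. We have an exact sequence
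\begin{equation}\label{meridian}
H_3(M)\xrightarrow{\ \cdot y\ }\ZZ\to H_2(M^\circ)\to H_2(M)\to 0,
\end{equation}
where $1\in\ZZ$ maps to the meridian $2$-sphere.

If $b_3(M)>0$, choose $y$ so that the first map is onto. Then $H_2(M')\cong H_2(M)$, and $b_3(M')=b_3(M)-2$. So we may assume that $b_3(M)=0$, in which case $H_3(M)\cong H^3(M)\cong\Tors H_2(M)$.

If this group is nonzero, take $y\ne 0$. The first map of \eqref{meridian} is now zero, so $H_2(M')$ is an extension of $H_2(M)$ by $\ZZ$, and $b_3(M')=0$. The extension does not split. Indeed, a splitting would give a class in $H^2(M^\circ)$ taking the value $1$ on the meridian. Its coboundary would be the Thom class in $H^3(M,M^\circ)$, so the Poincar\'e dual of $y$ would vanish. Therefore the injection $\Tors H_2(M')\to\Tors H_2(M)$ is not surjective, and we are done by induction on the order of the torsion subgroup.
\end{proof}

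\subsection{Realizing the invariants}
If $H_3(M)=0$ then $H^*(M)$ is torsion free. We attach to $M$ the lattice $L=H^2(M)$, the element $w=w_2(M)\in L/2L$, and the forms
$$\mu(x,y,z)=\langle xyz,[M]\rangle,\qquad p(x)=\langle p_1(M)x,[M]\rangle .$$
We use the following form of the classification; see also \cite{OV}.

\begin{thm}[Wall \cite{Wall}, Jupp \cite{Jupp}]\label{classification}
Two $6$-manifolds with $H_3=0$ are diffeomorphic if their systems $(L,w,\mu,p)$ are isomorphic. The system of any such manifold satisfies
\begin{equation}\label{congruence}
\mu(K,K,K)\equiv p(K)\pmod{48}\quad\text{for all $K\in L$ that reduce to $w$.}
\end{equation}
\end{thm}

Now fix a finitely generated free abelian group $L$ and an element $w\in L/2L$.

\begin{Def}
A pair $(\mu,p)$ of a symmetric trilinear form and a linear form on $L$ is \emph{admissible} if it satisfies \eqref{congruence}. A \emph{model} is one of the manifolds $N=\CP^3$, $\CP^2\times\CP^1$, $(\CP^1)^3$ together with a homomorphism $\phi:L\to H^2(N)$ whose mod $2$ reduction takes $w$ to $w_2(N)$. The pair of a model is the pullback along $\phi$ of the forms of $N$.
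\end{Def}

The pair of a model is admissible, and replacing $\phi$ by $-\phi$ negates it. So the sums of pairs of models form a subgroup of the group of admissible pairs.

Let $W\in L$ lift $w$, and let $g(x)$ be the integer $(\mu(K,K,K)-p(K))/48$ for $K=W+2x$. Expanding $g(x+y)-g(x)-g(y)+g(0)$ shows that an admissible pair satisfies the Wu relation
\begin{equation}\label{wu}
\mu(x,x,y)+\mu(x,y,y)\equiv\mu(W,x,y)\pmod 2 .
\end{equation}

\begin{lemma}\label{generators}
Every admissible pair is a sum of pairs of models. Also, every symmetric trilinear form $L/2L\times L/2L\times L/2L\to\FF_2$ that satisfies \eqref{wu} is the reduction of $\mu$ for some admissible pair.
\end{lemma}
\begin{proof}
Choose a basis $x_1,\dots,x_n$ of $L$. If $w\ne0$ we take $x_1$ to be a lift of $w$, and the indices $i<j<l$ below run from $2$ to $n$. If $w=0$ they run from $1$ to $n$, and the first five rows of the table are omitted. We write $\mu_{ijl}$ for $\mu(x_i,x_j,x_l)$.

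Let $h$ be the hyperplane class of $\CP^2$ or $\CP^3$, let $t$ be that of $\CP^1$, and let $t_1,t_2,t_3$ be the three such classes on $(\CP^1)^3$. Then $\CP^3$ and $(\CP^1)^3$ are spin, and $w_2(\CP^2\times\CP^1)$ is the reduction of $h$. Consider the following models, where basis vectors that are not listed map to zero. The last column lists all the other nonzero coefficients of $\mu$.
$$
\begin{array}{c|l|l|l|l}
 & N & \phi & \text{coefficient} & \text{others}\\ \hline
1 & \CP^2\times\CP^1 & x_1,x_i\mapsto h,\ x_j\mapsto t & \mu_{1ij}=1 & \mu_{11j},\ \mu_{iij}\\
2 & \CP^3 & x_1\mapsto 2h,\ x_i\mapsto h & \mu_{1ii}=2 & \mu_{111},\ \mu_{11i},\ \mu_{iii}\\
3 & \CP^2\times\CP^1 & x_1\mapsto h,\ x_i\mapsto t & \mu_{11i}=1 & \\
4 & \CP^3 & x_1\mapsto 2h & \mu_{111}=8 & \\
5 & \CP^2\times\CP^1 & x_1\mapsto h+2t & \mu_{111}=6 & \\
6 & (\CP^1)^3 & x_i,x_j,x_l\mapsto t_1,t_2,t_3 & \mu_{ijl}=1 & \\
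7 & \CP^3 & x_i,x_j\mapsto h & \mu_{ijj}=1 & \mu_{iii},\ \mu_{iij},\ \mu_{jjj}\\
8 & (\CP^1)^3 & x_i\mapsto t_1+t_2,\ x_j\mapsto t_3 & \mu_{iij}=2 & \\
9 & \CP^3 & x_i\mapsto h & \mu_{iii}=1 &
\end{array}
$$
Given an admissible pair, we go down the table and subtract multiples of each model to clear the indicated coefficient. No row disturbs a coefficient cleared earlier. When $w\neq0$, the relation \eqref{wu} shows that $\mu_{1ii}$ and $\mu_{111}$ are even, so rows $2$, $4$, and $5$ suffice to clear them. When we reach row $8$, the same relation shows that $\mu_{iij}$ is even. So we reduce to $\mu=0$. The same procedure works modulo $2$, and this proves the second statement.

When $\mu=0$, the congruence \eqref{congruence} says that $24$ divides each $p(x_i)$, and that $48$ divides $p(x_1)$ if $w\ne0$. We have $p_1(\CP^3)=4h^2$ and $p_1((\CP^1)^3)=0$. So six times the model $x_i\mapsto h$ on $\CP^3$, minus the model $x_i\mapsto t_1+t_2+t_3$, has $\mu=0$ and $p(x_i)=24$, with $p$ zero on the other basis vectors. For $w\neq0$ the same combination of $x_1\mapsto 2h$ and $x_1\mapsto 2(t_1+t_2+t_3)$ has $\mu=0$ and $p(x_1)=48$. This clears $p$.
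\end{proof}

\begin{prop}\label{realizing}
For every admissible pair $(\mu,p)$ there is a $6$-manifold with $H_3=0$ and system $(L,w,\mu,p)$ that is obtained by surgeries on $2$-spheres from a connected sum of copies of $\CP^3$, $\CP^2\times\CP^1$, and $(\CP^1)^3$.
\end{prop}
\begin{proof}
Write $(\mu,p)$ as a nonempty sum of pairs of models. We add the models $x_i\mapsto t_1$ on $(\CP^1)^3$ and, if $w\ne0$, the model $x_1\mapsto h$ on $\CP^2\times\CP^1$. These have zero pair. Let $N$ be the connected sum of all the models, and let $\phi:L\to H^2(N)$ be the sum of their homomorphisms. Then $\phi$ takes $w$ to $w_2(N)$ and pulls back the forms of $N$ to $(\mu,p)$. Because of the added models, it is split injective.

Let $s_1,\dots,s_m$ be a basis for the kernel of the dual surjection $H_2(N)\to\Hom(L,\ZZ)$. The class $w_2(N)$ vanishes on each $s_i$. So we can do surgery on disjoint spheres representing these classes, and we call the result $N'$. By \ref{effect}, $H_2(N')=\Hom(L,\ZZ)$ is free, and comparing Euler characteristics gives $b_3(N')=0$. Hence $H_3(N')=0$.

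Let $Z$ be the trace of the surgeries. Up to homotopy it is obtained from $N$ by attaching $3$-cells along the $s_i$, and from $N'$ by attaching $4$-cells. So restriction identifies $H^2(Z)$ both with $\phi(L)\subset H^2(N)$ and with $H^2(N')$, and likewise modulo $2$. The classes $w_2(Z)$ and $p_1(Z)$ restrict to those of $N$ and of $N'$, and $[N]$ and $[N']$ are homologous in $Z$. Thus $N'$ has the system $(L,w,\mu,p)$.
\end{proof}

\subsection{Existence of involutions}

\begin{thm}\label{structure}
Every $6$-manifold is obtained by surgeries on $2$-spheres from a connected sum of copies of $\CP^3$, $\CP^2\times\CP^1$, and $(\CP^1)^3$.
\end{thm}
\begin{proof}
By \ref{removing} we can assume that $H_3=0$, and then the result follows from \ref{classification} and \ref{realizing}.
\end{proof}

\begin{thm}\label{main}
Every $6$-manifold has a maximal real involution. In particular, no closed simply connected smooth $6$-manifold is asymmetric.
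\end{thm}
\begin{proof}
This follows from \ref{structure}, \ref{standard}, and \ref{maximal}.
\end{proof}

\begin{remark}
It follows that a closed simply connected topological $6$-manifold with no locally linear involution is never smoothable. So the passage to nonsmoothable manifolds in the corrigendum to \cite{Kreck} could not have been avoided.
\end{remark}

\section{Applications to conjugation spaces}\label{conjugations}
In this section we decide which $3$-manifolds are fixed sets of conjugations on a given $6$-manifold. All cohomology in this section has $\FF_2$ coefficients, while homology is integral unless indicated.

\subsection{Equivariant cohomology of real involutions}\label{cohomology}
Let $C$ be the group of order two, with $H^*(BC)=\FF_2[u]$. For an involution of $M$ with fixed set $F$, let $r:H_C^*(M)\to H^*(F)[u]$ be restriction in Borel cohomology. The localization theorem says that $r$ is an isomorphism after inverting $u$. The involution is maximal if and only if $H_C^*(M)\to H^*(M)$ is onto; see \cite[Chapter VII]{Bredon}.

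\begin{Def}[Hausmann, Holm, and Puppe \cite{HHP}]
An involution of $M$ is a \emph{conjugation} if $H^*(M)$ is zero in odd degrees, and there are additive isomorphisms $\kappa:H^{2j}(M)\to H^j(F)$ and additive sections $\sigma:H^{2j}(M)\to H_C^{2j}(M)$ of the forgetful map such that
$$r\sigma(x)=\kappa(x)u^j+\text{terms of lower degree in $u$}.$$
\end{Def}

For a conjugation, $\kappa$ is a ring isomorphism \cite{HHP}, and $\kappa\, Sq^{2i}=Sq^i\kappa$ by a theorem of Franz and Puppe \cite{FP}. If $M$ is a $6$-manifold, then $F$ is a closed connected $3$-manifold, and $\kappa$ takes the Wu class $v_2(M)=w_2(M)$ to the Wu class $v_1(F)=w_1(F)$.

\begin{lemma}\label{kappa}
Let $\tau$ be a real involution of $M$. Each $x\in H^2(M)$ has a unique lift $\sigma(x)\in H_C^2(M)$ that vanishes at a fixed point. Write $r\sigma(x)=\kappa(x)u+x'$ with $\kappa(x)\in H^1(F)$ and $x'\in H^2(F)$. Then
$$\langle\kappa(x),\partial c\rangle=\langle x,\delta c\rangle\qquad\text{for all }c\in H_2(M,F).$$
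In particular $\kappa:H^2(M)\to H^1(F)$ is injective.
\end{lemma}
\begin{proof}
The involution acts trivially on $H^2(M)$, we have $H^1(M)=0$, and there is a fixed point. So the existence and uniqueness of $\sigma(x)$ follow from the Serre spectral sequence. By Lemma \ref{discs} and naturality, it is enough to check the formula on the sphere $S(\RR^{2,1})$, with $c$ a hemisphere. There the lift of the generator is the Thom class of $\RR^{1,1}$, and its restriction to the equator is $u$ times the generator. The injectivity of $\kappa$ follows from the surjectivity of $\delta$.
\end{proof}

\begin{prop}\label{isconjugation}
If $H^3(M)=0$, then every maximal real involution of $M$ is a conjugation.
\end{prop}
\begin{proof}
Maximality gives $\dim H^1(F)=\dim H^2(M)$, so the map $\kappa$ of \ref{kappa} is an isomorphism. In degree four, choose any additive section $\sigma$. By subtracting multiples of $u^4$ and classes $u^2\sigma(x)$ with $x\in H^2(M)$, we can arrange that $r\sigma(y)$ has degree at most two in $u$ for all $y \in H^4(M)$. We let $\kappa(y)$ be its coefficient of $u^2$. In degree six we use the Gysin class of a fixed point, which restricts to $u^3$ times the generator of $H^3(F)$.

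It remains to show that $\kappa$ is an isomorphism in degree four. The equivariant Euler class $e$ of the normal bundle of $F$ is monic of degree three in $u$. For $x\in H^2(M)$ and $y\in H^4(M)$, the localization formula for the pushforward to a point gives
$$\langle xy,[M]\rangle=\langle r\sigma(x)\,r\sigma(y)/e,[F]\rangle=\langle\kappa(x)\kappa(y),[F]\rangle .$$
By Poincar\'e duality $\kappa:H^4(M)\to H^2(F)$ is injective, and its source and target have the same dimension.
\end{proof}

\subsection{Changing the fixed set}\label{changing}
The next lemma is a variant, allowing nonorientable manifolds, of the bordism criteria for surgery equivalence of Cochran, Gerges, and Orr \cite{CGO}.

\begin{lemma}\label{threemanifolds}
Let $F_0$ and $F$ be closed connected $3$-manifolds, and suppose there is an isomorphism $H^1(F_0)\cong H^1(F)$ that preserves triple cup products and $w_1$. Then $F$ is obtained by surgery on a framed link in $F_0$ whose components are zero in $H_1(F_0;\FF_2)$.
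\end{lemma}
\begin{proof}
Let $A=H_1(F_0;\FF_2)$. Both manifolds map to $BA$, by maps that are onto on $\pi_1$, and both have $w_1$ pulled back from the same $w\in H^1(BA)$. Since $\Omega_q^{SO}=0$ for $q=1,2,3$, the $w$-twisted oriented bordism group of $BA$ in dimension three is $H_3(BA;\ZZ^w)$. This group is killed by $2$, by the K\"unneth theorem, so it injects into $H_3(BA;\FF_2)$. The class of a $3$-manifold there is determined by its triple cup products. So there is a connected cobordism $V$ from $F_0$ to $F$, with a map to $BA$ that extends the given ones and pulls $w$ back to $w_1(V)$.

Give $V$ a handle decomposition relative to $F_0$ with handles of index $1$, $2$, and $3$. The core of a $1$-handle can be closed up by an arc in $F_0$ to a circle that is null homotopic in $BA$, and hence orientation preserving. Surgery on this circle, pushed into the interior of $V$, trades the $1$-handle for a $2$-handle, and the map to $BA$ extends over the new cobordism. We trade the $3$-handles in the same way, starting from $F$. Then only $2$-handles remain, and their attaching circles are null homotopic in $BA$.
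\end{proof}

\begin{prop}\label{stably}
Let $M$ have a real involution with fixed set $F_0$, and let $F$ be as in Lemma \ref{threemanifolds}. Then for some $k$ the manifold $M\#k(S^3\times S^3)$ has a real involution with fixed set $F$.
\end{prop}
\begin{proof}
Let $\gamma_1,\dots,\gamma_k$ be the components of the link, and choose $c_i\in H_2(M,F_0)$ with boundary $[\gamma_i]$. By \ref{kappa} the class $\delta c_i$ is zero modulo $2$, say $\delta c_i=2y_i$. The image of $y_i$ in $H_2(M,F_0)$ has double $2y_i$ and boundary zero. So after subtracting it from $c_i$ we have $\delta c_i=0$. Lemma \ref{discs} now gives disjoint null homologous invariant spheres with equators $\gamma_i$. We apply Lemma \ref{equivariantsurgery} to each in turn, with the framings of the link.
\end{proof}

\subsection{Cancelling copies of $S^3\times S^3$}\label{cancelling}
As in Olbermann's work, we remove the extra homology by surgeries away from the fixed set. We need the theorem of Zhubr \cite{Zhubr} that Wall's splitting is unique: if $M$ and $M'$ are $6$-manifolds with $b_3=0$ and $M\#k(S^3\times S^3)\cong M'\#k(S^3\times S^3)$, then $M\cong M'$.

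For the next two results we fix a $6$-manifold $M$ with $H^3(M)=0$. Equivalently, $b_3(M)=0$ and $H_2(M)$ has no $2$-torsion.

\begin{lemma}\label{free}
Suppose $N=M\#k(S^3\times S^3)$ has a real involution whose fixed set satisfies $b(F)=b(M)$. Then $H=H_3(N)/\Tors$ is a free $\ZZ[C]$-module of rank $k$.
\end{lemma}
\begin{proof}
Invert $u$ in the Serre spectral sequence for $H_C^*(N)$. The $q^{th}$ row of $E_2$ is then the Tate cohomology $\widehat H^*(C;H^q(N))$, and the abutment has rank $b(F)$ over $\FF_2[u^{\pm1}]$. The only nonzero rows have $q\in\{0,2,3,4,6\}$, and the even rows have total rank $b(M)$.

By \ref{kappa}, the class $1$ and the classes $\sigma(x)$ for $x$ in a basis of $H^2(N)$ are linearly independent in the abutment. So no differential hits rows $0$ and $2$. Row $6$ consists of permanent cycles, because of the Gysin class of a fixed point. This leaves $d_2$ from row $4$ to row $3$. For $y$ in row $4$ and $z$ in row $3$ we have $yz=0$ and $d_2z=0$, so $(d_2y)z=0$. The pairing of row $3$ with itself into row $6$ is nondegenerate, so $d_2y=0$.

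Thus the spectral sequence collapses, and row $3$ is zero because $b(F)=b(M)$. So $H/2H=H_3(N;\FF_2)$ is free over $\FF_2[C]$. Every $\ZZ[C]$-lattice is a sum of copies of the trivial, sign, and regular representations, and only the last can occur in $H$.
\end{proof}

\begin{prop}\label{cancel}
Under the hypotheses of Lemma \ref{free}, $M$ has a real involution with fixed set diffeomorphic to $F$.
\end{prop}
\begin{proof}
The involution of $S^3\times S^3$ that swaps the factors is real, with fixed set $S^3$. By taking the connected sum with it if necessary, we can assume that $k$ is even. We will show that if $k>0$ then $k$ can be lowered by two without changing $F$.

\emph{Choosing a homology class.} Let $H^\pm=(1\pm\tau)H$. By \ref{free} these are the $\pm1$ eigenlattices of $\tau$, and each is a direct summand of rank $k$. The intersection form on $H$ is unimodular and alternating, and $\tau y\cdot\tau y'=-y\cdot y'$. In particular $H^+$ is isotropic.

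The class $[F]$ is invariant. We regard it as an element of $H^+$ if $F$ is orientable, and of $H^+/2H^+$ if not. Choose a primitive $f\in H^+$ of which $[F]$ is a multiple, and choose $v\in H$ with $(1+\tau)v=f$.

We claim that $v\cdot f=v\cdot\tau v$ is even. The formula $\beta(y,y')=y\cdot(1+\tau)y'$ defines a nondegenerate symmetric form on $H/(2,1+\tau)H\cong\FF_2^k$. By Arnold's lemma \cite{Arnold}, $y\cdot\tau y\equiv y\cdot[F]\pmod 2$ for all $y$, since the intersection points of $y$ and $\tau y$ away from $F$ come in pairs. If $[F]$ is zero modulo $2$, the claim follows. Otherwise $[F]\equiv f$, so $\beta(y,y)=\beta(y,v)$ for all $y$. Then $v$ is characteristic for $\beta$, so $\beta(v,v)\equiv k\equiv 0$, which is the claim.

Define $\psi:H^-\to\ZZ$ by $\psi((1-\tau)y)=y\cdot f$. This is well defined because $H^+$ is isotropic, and onto because $f$ is primitive. The class of $(1-\tau)v$ in $H^-/2H^-$ is nonzero, since $f\notin 2H^+$, and $\psi$ is even on it. So this class contains a primitive element of $\ker\psi$. Adding $(1-\tau)y$ to $v$ does not change $f$, and adds $2(1-\tau)y$ to $(1-\tau)v$. We can therefore assume that $(1-\tau)v$ is primitive and that $v\cdot f=0$.

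We now have $v\cdot\tau v=0$ and $v\cdot[F]=0$. Both $(1+\tau)v$ and $(1-\tau)v$ are primitive, so $v$ and $\tau v$ are linearly independent modulo every prime. Hence they span a direct summand of $H$ of rank two.

\emph{Embedding it.} Lift $v$ to $H_3(N)$. The group $H_3(N,N-F)$ is $\ZZ$ if $F$ is orientable and $\ZZ/2$ if not, and the image of $v$ in it is $v\cdot[F]=0$. So $v$ comes from $H_3(N-F)$. As $F$ has codimension three, $N-F$ is simply connected, and $v$ is represented by a $3$-sphere in $N-F$. We can assume that this sphere projects to a generic immersion in the open nonorientable manifold $Q=(N-F)/\tau$, which has fundamental group $C$.

By \cite[Theorem 5.2]{WallBook}, this immersion is regularly homotopic to an embedding if its self-intersection invariant vanishes. The invariant lies in $\ZZ[C]/\{a+\bar a\}$, where $\bar\tau=-\tau$, and this group is $(\ZZ/2)\cdot1\oplus\ZZ\cdot\tau$. By the same theorem, twice the coefficient of $\tau$ is $\pm\, v\cdot\tau v=0$. The coefficient of $1$ can be changed by introducing a double point in a small ball. So $v$ is represented by a sphere $\Sigma\subset N-F$ that embeds in $Q$. In other words, $\Sigma$ is embedded and disjoint from $\tau\Sigma$.

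\emph{The surgery.} The normal bundle of $\Sigma$ is trivial, so we can do equivariant surgery on $\Sigma\cup\tau\Sigma$. This gives a $6$-manifold $N'$ with an involution whose fixed set is $F$. Since $v$ and $\tau v$ span a direct summand, the map $H_3(N)\to\ZZ^2$ given by intersecting with them is onto. The analog of \eqref{meridian} then shows that $H_2(N')\cong H_2(N)$ and that both meridian spheres are null homologous. So $N\cong N'\#2(S^3\times S^3)$. The discs of Lemma \ref{discs} can be made to miss $\Sigma\cup\tau\Sigma$, so the involution of $N'$ is real.

By Wall's splitting theorem \cite[Theorem 1]{Wall}, $N'$ is the connected sum of a $6$-manifold with $b_3=0$ and $k-2$ copies of $S^3\times S^3$. By Zhubr's theorem that manifold is $M$. We are done by induction on $k$.
\end{proof}

\subsection{The realization theorem}

\begin{thm}\label{realization}
Let $M$ be a $6$-manifold with $H^3(M)=0$, and let $F$ be a closed connected $3$-manifold. Then $M$ has a conjugation with fixed set diffeomorphic to $F$ if and only if there is an isomorphism $H^2(M)\to H^1(F)$ that preserves triple cup products and takes $w_2(M)$ to $w_1(F)$.
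\end{thm}
\begin{proof}
The condition is necessary by the properties of $\kappa$ recalled in \ref{cohomology}.

Conversely, by \ref{main} and \ref{isconjugation} there is a real conjugation on $M$, with some fixed set $F_0$. By the necessity just noted, $F_0$ and $F$ satisfy the hypothesis of \ref{threemanifolds}. So by \ref{stably} there is a real involution of some $M\#k(S^3\times S^3)$ with fixed set $F$. We have $b(F)=b(M)$, so \ref{cancel} gives a real involution of $M$ with fixed set $F$. It is maximal, and therefore a conjugation by \ref{isconjugation}.
\end{proof}

\begin{cor}\label{allmanifolds}
A $6$-manifold $M$ has a conjugation if and only if $H^3(M)=0$. Every closed connected $3$-manifold is the fixed set of a conjugation on a $6$-manifold.
\end{cor}
\begin{proof}
The first statement follows from \ref{main} and \ref{isconjugation}.

For the second, let $F$ be given, and choose a lattice $L$ with $L/2L=H^1(F)$. Put $w=w_1(F)$. The triple cup product form of $F$ satisfies \eqref{wu}, because $x^2y+xy^2=Sq^1(xy)=w_1(F)xy$. By \ref{generators} it lifts to an admissible pair, and by \ref{realizing} this pair belongs to a $6$-manifold $M$ with $H_3(M)=0$. Now apply \ref{realization}.
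\end{proof}

\begin{thebibliography}{CRW72}

\bibitem[Arn71]{Arnold}
V.~I. Arnold, \emph{On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms}, Funct. Anal. Appl. \textbf{5} (1971), 169--176.

\bibitem[Bre72]{Bredon}
G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[BH78]{BH}
W.~Browder and W.~C. Hsiang, \emph{Some problems on homotopy theory, manifolds and transformation groups}, Proc. Sympos. Pure Math. \textbf{32}, Part 2, Amer. Math. Soc., 1978, 251--267.

\bibitem[CGO01]{CGO}
T.~D. Cochran, A.~Gerges, and K.~Orr, \emph{Dehn surgery equivalence relations on $3$-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{131} (2001), 97--127.

\bibitem[CRW72]{CRW}
P.~E. Conner, F.~Raymond, and P.~J. Weinberger, \emph{Manifolds with no periodic maps}, Proceedings of the Second Conference on Compact Transformation Groups, Part II, Lecture Notes in Math. \textbf{299}, Springer, 1972, 81--108.

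\bibitem[FP06]{FP}
M.~Franz and V.~Puppe, \emph{Steenrod squares on conjugation spaces}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 187--190.

\bibitem[HHP05]{HHP}
J.-C. Hausmann, T.~Holm, and V.~Puppe, \emph{Conjugation spaces}, Algebr. Geom. Topol. \textbf{5} (2005), 923--964.

\bibitem[Jup73]{Jupp}
P.~E. Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge Philos. Soc. \textbf{73} (1973), 293--300.

\bibitem[Kre09]{Kreck}
M.~Kreck, \emph{Simply connected asymmetric manifolds}, J. Topol. \textbf{2} (2009), 249--261; corrigendum, J. Topol. \textbf{4} (2011), 254--255.

\bibitem[OV95]{OV}
C.~Okonek and A.~Van de Ven, \emph{Cubic forms and complex $3$-folds}, Enseign. Math. (2) \textbf{41} (1995), 297--333.

\bibitem[Olb08]{Olb1}
M.~Olbermann, \emph{Conjugations on $6$-manifolds}, Math. Ann. \textbf{342} (2008), 255--271.

\bibitem[Olb12]{Olb2}
M.~Olbermann, \emph{Conjugations on $6$-manifolds with free integral cohomology}, Math. Ann. \textbf{353} (2012), 65--93.

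\bibitem[Pup95]{Puppe}
V.~Puppe, \emph{Simply connected $6$-dimensional manifolds with little symmetry and algebras with small tangent space}, Prospects in topology, Ann. of Math. Stud. \textbf{138}, Princeton Univ. Press, 1995, 283--302.

\bibitem[Pup07]{PuppeSurvey}
V.~Puppe, \emph{Do manifolds have little symmetry?}, J. Fixed Point Theory Appl. \textbf{2} (2007), 85--96.

\bibitem[Wal66]{Wall}
C.~T.~C. Wall, \emph{Classification problems in differential topology. V. On certain $6$-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

\bibitem[Wal99]{WallBook}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Math. Surveys Monogr. \textbf{69}, Amer. Math. Soc., 1999.

\bibitem[Zhu77]{Zhubr}
A.~V. Zhubr, \emph{A decomposition theorem for simply connected $6$-manifolds}, J. Soviet Math. \textbf{8} (1977), 554--561.

\end{thebibliography}

\end{document}
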